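\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\MT}{T_{\rm mix}}
\DeclareMathOperator{\Supp}{supp}
\DeclareMathOperator{\Newt}{Newt}
\DeclareMathOperator{\Diam}{diam}
\newtheorem{Definition}{Definition}[section]
\newtheorem{Proposition}[Definition]{Proposition}
\newtheorem{Theorem}[Definition]{Theorem}
\newtheorem{Assumption}[Definition]{Assumption}
\newtheorem{Lemma}[Definition]{Lemma}
\newtheorem{Remark}[Definition]{Remark}
\newtheorem{Example}[Definition]{Example}
\newtheorem{Corollary}[Definition]{Corollary}
\numberwithin{equation}{section}

\title{Cutoff for affine recursions with random multipliers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We find the total variation mixing time of $X_{n+1}=A_nX_n+B_n \pmod p$ with random
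multipliers $A_n$, for every large prime $p$ and typical values of these multipliers.
There is cutoff as soon as they involve two independent parameters. In particular, simple
random walk on the graph generated by $k$ random affine maps of $\Fp$ has cutoff, at time
$h_k^{-1}\log p$ if $k\ge3$, and at time $\frac2\pi\log p\,\log\log p/\log\log\log p$ if $k=2$.
With a single parameter and no drift there is no cutoff, and we identify the limit profile.
All results are unconditional.
\end{abstract}

\section{Introduction}
Let $\{X_n\}$ be a Markov chain on $\Fp$ for which the uniform law $\pi$ is invariant.
Its distance from equilibrium and its mixing time are
\[
D(n):=\max_{x\in\Fp}\|\PP_x(X_n=\cdot)-\pi\|_{\TV},\qquad
\MT(\epsilon):=\inf\{n\ge0 \mid D(n)\le\epsilon\},
\]
where $\|\nu-\pi\|_{\TV}=\frac12\sum_y|\nu(y)-\pi(y)|$. A family of such chains has
\emph{cutoff} at $T_p$ if $\MT(\epsilon)/T_p\to1$ as $p\to\infty$, for all
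$\epsilon\in(0,1)$ (see \cite[Chapter 18]{LP17}). We are concerned with the recursions
\begin{equation}\label{eq:rec}
X_{n+1}=A_nX_n+B_n \pmod p,
\end{equation}
in which the pairs $(A_n,B_n)$ are i.i.d.\ and take a bounded number of values.

Chung, Diaconis and Graham \cite{CDG87} analyzed \eqref{eq:rec} as a model of a random number
generator. For $A_n\equiv2$ and $B_n$ uniform on $\{-1,0,1\}$, they showed that
$O(\log p\log\log p)$ steps always suffice, and that $O(\log p)$ steps suffice for most moduli.
Eberhard and Varj\'u \cite{EV21} proved cutoff for this chain, again for most moduli.
Breuillard and Varj\'u \cite{BV22} took for $A_n\equiv a$ a typical element of $\Fp$.
Assuming the Riemann hypothesis for Dedekind zeta functions, they obtained cutoff for most
primes and most $a$. Less is known when the multiplier itself changes at random. For a fixed
law of $A_n$ on the positive integers, Hildebrand \cite{H93} proved the upper bound
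$O((\log p)^2)$, and $O(\log p\log\log p)$ under further conditions. He showed in \cite{H22} that
the mixing time has order $(\log p)^2$ when $A_n$ is uniform on $\{2,1/2\}$.

\medskip
Random multipliers also arise in the study of walks with randomly chosen generators.
On abelian groups such walks have cutoff at an entropic time when the number $k$ of
generators diverges suitably \cite{HO21}, and have none when $k$ is bounded \cite{DSC94}
(see \cite{BHS26} for a general criterion). At the other extreme, random regular graphs of fixed
degree have cutoff \cite{LS10}. The graph on $\Fp$ generated by a fixed number of random
\emph{affine} maps lies between these two models. It is not locally a tree, affine maps in one
dimension expand poorly \cite{K84}, and its simple random walk is an instance of
\eqref{eq:rec}. To our knowledge, neither cutoff nor the first order asymptotics of the mixing
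time has been established for it.

\medskip
We answer the cutoff question for these graphs, and more generally for \eqref{eq:rec} with $A_n$ a
random monomial in $d$ typical elements of $\Fp^\times$, apart from the case of $d=1$ with drift.
The exponents of $A_0\cdots A_{n-1}$ form a random walk on $\ZZ^d$, whose behavior decides the
outcome (see Theorem \ref{Thm:Main}):
\begin{itemize}
\item if $d=1$ and this walk is centered, there is no cutoff;
\item if $d=2$ and it is centered, there is cutoff at a time of order
$\log p\,\log\log p/\log\log\log p$;
\item if $d\ge2$ and it is transient, there is cutoff at a time of order $\log p$.
\end{itemize}
No prime is excluded, and no hypothesis on zeta functions is needed.

\subsection{Framework and main results}
Fix $d\ge1$ and $e\ge0$, and set $\Lambda:=\ZZ[t_1^{\pm1},\dots,t_d^{\pm1}]$ and
$\mathcal O:=\Lambda[s_1,\dots,s_e]$. For $m\in\ZZ^d$ and $P\in\mathcal O$, write $(m,P)$ for the
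formal affine map $x\mapsto t^mx+P$. These maps form a group under composition,
\[
(m,P)(m',P')=(m+m',P+t^mP').
\]
Let $\mu$ be a finitely supported probability measure on this group, not depending on $p$, and let
$\Gamma$ be the subgroup generated by $\Supp\mu$. For i.i.d.\ $g_1,g_2,\dots$ of law $\mu$, put
\[
W_n=(Z_n,F_n):=g_1g_2\cdots g_n,\qquad R_n:=\sharp\{Z_0,\dots,Z_n\}.
\]
We denote the covariance matrix of $Z_1$ by $\Sigma$, or by $\sigma^2$ when $d=1$.

\begin{Assumption}\label{Ass}
(a) The possible values of $Z_1$ generate the group $\ZZ^d$. \quad (b) $\Gamma$ is not abelian.
\end{Assumption}

Two parameters of $\mu$ enter our result. The first is the asymptotic entropy $h$, for which
\begin{equation}\label{eq:SMB}
h=\lim_{n\to\infty}\frac1nH(W_n)=-\lim_{n\to\infty}\frac1n\log\mu^{*n}(W_n)\qquad\text{a.s.}
\end{equation}
(see \cite{D80,KV83}; here $H$ is Shannon entropy). To define the second, associate with $g=(m,P)$
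and $g'=(m',P')$ the difference between the translation parts of $gg'$ and $g'g$, namely
\[
Q_{g,g'}:=(t^m-1)P'-(t^{m'}-1)P .
\]
The commutator subgroup $[\Gamma,\Gamma]$ is the $\Lambda$-submodule of $\mathcal O$ generated by
$\{Q_{g,g'}\mid g,g'\in\Supp\mu\}$. We let $r\ge1$ be its rank.

Given a prime $p$ and $\omega=(a,b)\in\Omega_p:=(\Fp^\times)^d\times\Fp^e$, the substitution
$t=a$, $s=b$ turns each $g$ into an affine bijection $g^\omega$ of $\Fp$. We study the chain
$X_{n+1}=g_{n+1}^\omega(X_n)$, and write $D_\omega(n)$ and $\MT^\omega(\epsilon)$ for its distance
from equilibrium and its mixing time. The function $D_\omega$ is non-increasing. Reversing the
order of the steps shows that
\begin{equation}\label{eq:law}
\text{under $\PP_x$, the variable $X_n$ has the law of }\ a^{Z_n}x+F_n(\omega).
\end{equation}
Throughout, $\omega$ is uniform on $\Omega_p$ and $\mathbf E$ denotes the average over $\omega$.
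The symbols $\PP,\EE$ refer to all other randomness.

\begin{Theorem}\label{Thm:Main}
Suppose Assumption \ref{Ass} holds. As $p\to\infty$ through the primes, the following limits hold
in probability with respect to $\omega$.

\smallskip\noindent
(a) Let $d=1$ and $\EE Z_1=0$, and let $\mathcal W:=\max_{[0,1]}B-\min_{[0,1]}B$ for a standard
Brownian motion $B$. Then for every $u>0$,
\[
D_\omega\Big(\Big\lfloor u\,\Big(\frac{\log p}{\log\log p}\Big)^2\Big\rfloor\Big)
\longrightarrow\PP\Big(\mathcal W<\frac{2}{r\sigma\sqrt u}\Big)\in(0,1).
\]
In particular, there is no cutoff.

\smallskip\noindent
(b) Let $d=2$ and $\EE Z_1=0$. Then $\MT^\omega(\epsilon)/T_p\to1$ for all $\epsilon\in(0,1)$, where
\[
T_p:=\frac{1}{\pi r\sqrt{\det\Sigma}}\cdot\frac{\log p\,\log\log p}{\log\log\log p}.
\]

\noindent
(c) Let $d\ge3$, or let $d=2$ and $\EE Z_1\ne0$. Then $h>0$ and
$\MT^\omega(\epsilon)/(h^{-1}\log p)\to1$ for all $\epsilon\in(0,1)$.
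\end{Theorem}

\begin{Remark}
The lower bounds on $D_\omega$ hold for every $\omega$. The upper bounds cannot, as
$a=(1,\dots,1)$ shows. We do not treat $d=1$ with $\EE Z_1\neq0$, which includes the constant
multiplier chain of \cite{BV22}, and we do not determine the cutoff window.
\end{Remark}

By \eqref{eq:law}, the chain is far from equilibrium as long as $W_n$ is confined to $o(p)$
elements of $\Gamma$. In case (c) this is decided by \eqref{eq:SMB}. For the other two cases set
\[
\kappa_n:=\sqrt n\ \ \text{ if } d=1,\qquad \kappa_n:=\log n\ \ \text{ if } d=2.
\]
We prove the following in Section \ref{Sec:RW}. The order of the entropy on wreath products over
$\ZZ$ and $\ZZ^2$ is due to Erschler \cite{E03}; here we need the constant.

\begin{Proposition}\label{Prop:Count}
Suppose Assumption \ref{Ass} holds, $d\le2$ and $\EE Z_1=0$. For any $\rho_n\asymp n/\kappa_n$ there
are sets $\Gamma_n\subset\Gamma$ such that
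\[
\log\sharp\Gamma_n\le(1+o(1))\,\frac r2\,\rho_n\log\kappa_n,\qquad
\PP(W_n\notin\Gamma_n,\ R_n\le\rho_n)\to0 .
\]
\end{Proposition}

For the upper bounds we follow \cite{EV21,BV22} in discarding the values of $F_n$ that are too
likely. As in \cite{BV22}, we then average the collision probability over $\omega$, which amounts to
counting zeros of the difference of two copies of $F_n$. When $d\ge2$, the Lang--Weil bound gives
the required count provided this difference has, on average, one irreducible factor modulo the
given prime $p$. Establishing this is the main step. Irreducibility of bivariate polynomials with
independent $\pm1$ coefficients was studied in \cite{BK17}. Our coefficients are dependent and we
work in characteristic $p$, so we use instead Newton polygons, in the manner of Ostrowski and Gao
\cite{G01}. We reveal the coefficients of $F_n$ near the boundary of the convex hull of the walk,
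except in boundedly many small clusters. This costs little entropy, and it makes the Newton polygon
of the difference nearly indecomposable. The outcome is Proposition \ref{Prop:Transfer}, proved in
Section \ref{Sec:Irr}. Theorem \ref{Thm:Main} is then deduced in Section \ref{Sec:Mix}.

\section{Cutoff in random affine graphs}

\begin{Example}[Random affine graphs]\label{Ex:Graph}
Fix $k\ge2$, take $d=e=k$, and let $\phi_j(x):=t_jx+s_j$ for $j\le k$. Then
$\phi_1^\omega,\dots,\phi_k^\omega$ are independent uniformly chosen affine bijections of $\Fp$.
Let $G_{p,k}$ be the $2k$-regular multigraph that joins each $x\in\Fp$ to each
$\phi_j^\omega(x)$. By the Magnus embedding \cite{M39}, the $\phi_j$ generate the free metabelian
group of rank $k$. Let $h_k$ be the asymptotic entropy of simple random walk on that group.
\end{Example}

\begin{Corollary}\label{Cor:Graph}
In the sense of Theorem \ref{Thm:Main}, simple random walk on $G_{p,k}$ has cutoff at
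\[
\frac2\pi\cdot\frac{\log p\,\log\log p}{\log\log\log p}\quad\text{if }k=2,
\qquad\qquad \frac{\log p}{h_k}\quad\text{if }k\ge3 .
\]
For all $k\ge2$, the directed walk, which applies a uniformly chosen $\phi_j^\omega$ at each step,
has cutoff at $\log p/\log k$. Consequently $\Diam G_{p,k}\le(2+o(1))\log p/\log k$ with
probability tending to one.
\end{Corollary}

\begin{proof}
For $\mu$ uniform on $\{\phi_j^{\pm1}\}$, the walk $Z$ is simple random walk on $\ZZ^k$. If
$k\ge3$, apply Theorem \ref{Thm:Main}(c). If $k=2$, the module $[\Gamma,\Gamma]$ is generated by
one commutator, so $r=1$, while $\sqrt{\det\Sigma}=\frac12$; apply part (b). For $\mu$ uniform on
$\{\phi_j\}$ we have $\EE Z_1\neq0$, and the term of $F_n$ of degree $i-1$ in $t$ identifies $g_i$.
Hence $h=\log k$ and part (c) applies. Finally, any two vertices are within distance $2n$ once
$D_\omega(n)<\frac12$.
\end{proof}

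Thus the directed walk mixes as early as its out-degree permits. When $k=2$, allowing the inverse
maps slows it down by an unbounded factor.

\begin{Example}[Independent coefficients]
In \eqref{eq:rec}, let $A_n$ take $d\ge2$ typical values $a_1,\dots,a_d$ with fixed positive
probabilities. Let $B_n$ be independent of $A_n$, with a fixed, finitely supported, non-constant
law on $\ZZ$. Theorem \ref{Thm:Main}(c) gives cutoff at $h^{-1}\log p$. If $B_n$ is never zero,
then $W_n$ determines all the steps, and $h$ is the sum of the entropies of the two laws.
\end{Example}

\begin{Example}[One multiplier and its inverse]
Let $A_n$ be uniform on $\{a,a^{-1}\}$ and, independently, let $B_n$ be uniform on $\{-1,0,1\}$.
Theorem \ref{Thm:Main}(a) applies with $r=\sigma=1$. So for typical $a$ the mixing time has order
$(\log p/\log\log p)^2$, compared with $(\log p)^2$ for $a=2$ \cite{H22}.
\end{Example}

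\section{Random walk consequences of Assumption \ref{Ass}}\label{Sec:RW}

We first isolate independent fair bits on which $F_n$ depends linearly. Section \ref{Subsec:Rec}
counts these bits in the recurrent case, and Section \ref{Subsec:Hull} describes the convex hull of
the walk when $d\ge2$. Constants may depend on $\mu$ and on any parameter held fixed as
$n\to\infty$.

Choose pairs $(f_k,f_k')$ in $\Supp\mu$, $k\le r$, such that the polynomials $Q_k:=Q_{f_k,f'_k}$ are
linearly independent over $\Lambda$. The sets $\{f_k,f_k'\}$ are then distinct and have two
elements each. Let $\chi_0,\chi_1,\dots$ be auxiliary i.i.d.\ fair bits, called \emph{marks}.
A time $0\le i\le n-2$ is a \emph{switch of type} $\tau(i)=k$ if
\[
\chi_i=1,\qquad\chi_{i+1}=0,\qquad\{g_{i+1},g_{i+2}\}=\{f_k,f_k'\}.
\]
Its \emph{bit} is $\varepsilon_i:=\mathbf 1\{g_{i+1}=f_k\}$. The \emph{skeleton} $\mathcal S$
consists of the marks and of the word obtained from $g_1,\dots,g_n$ by putting the two steps of
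each switch in the order $(f'_k,f_k)$.

The pairs of steps selected by the marks are disjoint. Hence reordering a switch changes neither
the probability of the word, nor the set of switches, nor $Z_n$, nor $Z_i$ for any switch $i$.
So given $\mathcal S$, the $\varepsilon_i$ are i.i.d.\ fair bits and
\begin{equation}\label{eq:switch}
F_n=F_n^0+\sum_{i\text{ switch}}\varepsilon_i\,t^{Z_i}Q_{\tau(i)},
\end{equation}
where $F_n^0$ is determined by $\mathcal S$. Let
$\mathcal F_i:=\sigma(g_1,\dots,g_i,\chi_0,\dots,\chi_{i-1})$. The event that $i$ is a switch of
type $k$ lies in $\mathcal F_{i+2}$, is independent of $\mathcal F_i$, and has probability
$c_k:=\mu(f_k)\mu(f'_k)/2$.

\begin{Lemma}\label{Lem:h}
In case (c) of Theorem \ref{Thm:Main}, $h>0$.
\end{Lemma}

\begin{proof}
By \eqref{eq:switch}, $H(W_n)\ge H(F_n\mid\mathcal S)$ is at least $\log2$ times the expected
number of sites that carry a switch of type $1$. Considering first visits, this number is at least
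$c_1\EE R_{n-2}$. Since $Z$ is transient, $\EE R_n$ grows linearly.
\end{proof}

\subsection{Recurrent case: $d\le2$ and $\EE Z_1=0$}\label{Subsec:Rec}
Here $Z$ is irreducible and recurrent, and $\EE R_n=O(n/\kappa_n)$. When $d=2$ we use the classical
law of large numbers for the range \cite{DE51,JP70,LG86}:
\begin{equation}\label{eq:range}
\frac{\log n}{n}\,R_n\longrightarrow2\pi\sqrt{\det\Sigma}\qquad\text{in }L^1 .
\end{equation}
Fix $\epsilon\in(0,1)$. A site $z$ is \emph{rich} if for each $k\le r$ there are at least
$\kappa_n^{1-\epsilon}$ switches $i$ of type $k$ with $Z_i=z$.

\begin{Lemma}\label{Lem:Rich}
For fixed $\epsilon$ and $C$, the expected number of sites that lie within distance $C$ of
$\{Z_0,\dots,Z_n\}$ and are not rich is $o(n/\kappa_n)$.
\end{Lemma}

\begin{proof}
Fix $\delta>0$. The sites first visited after time $(1-\delta)n$ have expected number at most
$C'\sqrt\delta\,n/\kappa_n$, with $C'$ independent of $\delta$ once $n$ is large. Apply the Markov
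property at the remaining first visits. It then suffices to show that any fixed $z\in\ZZ^d$
receives $\kappa_n^{1-\epsilon}$ switches of each type before time $\delta n-2$, with probability
$1-o(1)$.

By recurrence, $z$ is hit before time $\delta n/4$ with probability $1-o(1)$. The return time $T$
satisfies $\EE[T\wedge(n+1)]=\EE R_n=O(n/\kappa_n)$. By Markov's inequality, the next
$\lceil\kappa_n^{1-\epsilon/2}\rceil$ excursions from $z$ therefore take at most $\delta n/4$ steps,
with probability $1-o(1)$. Along every second return to $z$, the events of having a switch of type
$k$ are independent with probability $c_k$. The law of large numbers finishes the proof.
\end{proof}

Let $V_n$ be the set of sites within distance $C$ of $\{Z_0,\dots,Z_n\}$. We take $C$ so large that
$V_n$ is connected and contains all $t$-exponents of $(t_1-1)F_n$. Rich sites are visited, so Lemma
\ref{Lem:Rich} gives
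\begin{equation}\label{eq:nbhd}
\EE[\sharp V_n-R_n]=o(n/\kappa_n).
\end{equation}
For $d=1$, this and Donsker's theorem yield
\begin{equation}\label{eq:range1}
R_n/\sqrt n\ \Longrightarrow\ \sigma\mathcal W .
\end{equation}

\begin{proof}[Proof of Proposition \ref{Prop:Count}]
View $\mathcal O$ as the free $\Lambda$-module on the monomials in $s$. Some $r$ of its coordinates
give a projection that is injective on $[\Gamma,\Gamma]$. If $(0,P)\in\Gamma$, then its commutator
with an element of multiplier $t_1$ shows that $(t_1-1)P\in[\Gamma,\Gamma]$. So the projection is
injective on all translations in $\Gamma$. It follows that $W_n$ is determined by $Z_n$ and these
$r$ coordinates of $(t_1-1)F_n$. Let $Y_n\in(\ZZ^r)^{V_n}$ be the vector of their coefficients.

Each coordinate of $F_n$ has the form $\sum_{j\le n}t^{Z_{j-1}}P_j$, with $P_j\in\Lambda$ a function
of $g_j$. Put $\varphi(\theta):=\EE e^{i\langle\theta,Z_1\rangle}$ and evaluate at $t=e^{i\theta}$.
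The cross term with indices $j<j'$ in the second moment equals $\varphi(\theta)^{j'-j-1}$ times a
bounded factor that does not depend on $j,j'$. Hence
\[
\EE\Big|\sum_{j\le n}e^{i\langle\theta,Z_{j-1}\rangle}P_j(e^{i\theta})\Big|^2
\le\frac{Cn}{|1-\varphi(\theta)|}\le\frac{C'n}{|\theta|^2},\qquad\theta\in[-\pi,\pi]^d,
\]
where the last step uses Assumption \ref{Ass}(a). Since $|e^{i\theta_1}-1|\le|\theta|$, Parseval's
identity gives $\EE\|Y_n\|_2^2=O(n)$.

By this and \eqref{eq:nbhd}, there are integers $\rho'_n=(1+o(1))\rho_n$ such that, outside an event
of probability $o(1)$, the inequality $R_n\le\rho_n$ implies $\sharp V_n\le\rho_n'$ and
$\|Y_n\|^2_2\le n\log\kappa_n$. Let $\Gamma_n$ be the set of values of $W_n$ compatible with these two
bounds. There are $O(n^d)$ choices for $Z_n$, and $e^{O(\rho_n)}$ choices for the connected set
$V_n\ni0$. Comparing with the volume of a ball, there are then at most
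$(Cn\log\kappa_n/\rho_n')^{r\rho_n'/2}$ choices for $Y_n$. As $n/\rho'_n\asymp\kappa_n$, the claim
follows.
\end{proof}

\subsection{The convex hull: $d\ge2$}\label{Subsec:Hull}
Let $\bar Z_n$ denote the first two coordinates of $Z_n$. The values of $\bar Z_1$ generate
$\ZZ^2$. By Donsker's theorem, there are invertible linear maps $S_n$ with $\|S_n\|=O(n^{-1/2})$ and
\begin{equation}\label{eq:Donsker}
\big(S_n\bar Z_{\lfloor nu\rfloor}\big)_{u\in[0,1]}\Longrightarrow(\mathbf B_u)_{u\in[0,1]}.
\end{equation}
If $\bar Z$ is centered, $S_n$ is a fixed matrix times $n^{-1/2}$ and $\mathbf B$ is planar Brownian
motion. Otherwise $S_n$ scales the direction of the drift by a multiple of $n^{-1}$ and the orthogonal
direction by a multiple of $n^{-1/2}$, and $\mathbf B_u=(u,B_u)$.

Fix an integer $K\ge3$, and set
\[
n_j:=\Big\lfloor\frac{jn}{K+1}\Big\rfloor,\qquad z_j:=\bar Z_{n_j}\quad(j\le K),\qquad
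\Delta:=\text{the convex hull of }\{z_1,\dots,z_K\}.
\]
The \emph{core} is the set of $y\in\ZZ^2$ such that $\Delta$ contains the disc of radius $n^{1/4}$
about $y$. A time $i$ is \emph{$\eta$-deep} if the convex hull of $\{S_n\bar Z_j\}_{j\le n}$ contains
the disc of radius $\eta$ about $S_n\bar Z_i$.

\begin{Lemma}\label{Lem:Hull}
Let $\epsilon>0$.

\noindent(i) For small enough $\eta>0$ and all large $n$, the expected number of times $i\le n$
that are not $\eta$-deep is at most $\epsilon n$.

\noindent(ii) Fix $\eta>0$. For large $K$ and then large $n$, with probability at least
$1-\epsilon$ the core contains every lattice point within distance $n^{1/4}$ of $\bar Z_i$, for all
$\eta$-deep $i$.

\noindent(iii) Fix $v_0$. For large $K$ and then large $n$, with probability at least $1-\epsilon$
the polygon $\Delta$ has at least $v_0$ vertices.
\end{Lemma}

\begin{proof}
(i) For each $u\in(0,1)$, the path $\mathbf B$ a.s.\ visits all four open quadrants based at
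$\mathbf B_u$. So $\mathbf B_u$ is interior to the convex hull of the path. Now use \eqref{eq:Donsker}
and integrate over $u$.

(ii) By \eqref{eq:Donsker} and continuity of $\mathbf B$, for large $K$ it has probability at least
$1-\epsilon$ that every $S_n\bar Z_j$ is within $\eta/2$ of $S_n\Delta$. Comparing support functions,
$S_n\Delta$ then contains the disc of radius $\eta/2$ about $S_n\bar Z_i$ for every $\eta$-deep $i$.
Thus $\Delta$ contains the disc of radius $c\eta\sqrt n$ about $\bar Z_i$.

(iii) The convex hull of $\mathbf B$ is a.s.\ not a polygon. For planar Brownian motion its
boundary is $C^1$ \cite{CHM89}. For $(u,B_u)$, a polygonal hull would force $|B_u|=O(u)$ near $0$.
The hull of $\{\mathbf B_{j/(K+1)}\}_{j\le K}$ converges to that of $\mathbf B$ as $K\to\infty$, so
its number of vertices tends to infinity. No three of these points are collinear, and
\eqref{eq:Donsker} transfers the statement to $\Delta$.
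\end{proof}

We also need arithmetic information on $z=(z_1,\dots,z_K)$. Put
\[
\ell:=\lceil\log n\rceil^{17},\qquad L:=\lceil\log n\rceil^{18},\qquad\gamma:=1/(10K^2).
\]
The $j$-th \emph{cluster} is the set of switches in $[n_j,n_j+\ell)$. For $y\in\ZZ^2$, we write
$\gcd(y)$ for the greatest common divisor of its two coordinates.

\begin{Definition}
We call $z$ \emph{generic} if for all distinct $i,j,k$:
\begin{enumerate}
\item[(G1)] $|\det(z_j-z_i,z_k-z_i)|\ge n^{1/4}\Diam\Delta$;
\item[(G2)] $|\langle u,z_i-z_j\rangle|\ge n^{1/4}$ for all $u\in\ZZ^2$ with $0<|u|\le2L$;
\item[(G3)] $|\sum_lq_lz_l|\ge n^{1/4}$ for all nonzero $q\in\ZZ^K$ with $\sum_lq_l=0$ and
$\max_l|q_l|\le n^{K\gamma}$;
\item[(G4)] $\gcd(z_i-z_j+u)\le n^\gamma$ for all $u\in\ZZ^2$ with $|u|\le2L$.
\end{enumerate}
\end{Definition}

We record three estimates. Given two values $m\ne m'$ of $\bar Z_1$, condition on which of the first
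$k$ steps belong to $\{m,m'\}$, and on all the other steps. Then $\bar Z_k$ is a constant plus a
binomial multiple of $m-m'$. Consequently, uniformly over $u\in\ZZ^2$ for which
$\langle u,\bar Z_1\rangle$ is not constant,
\begin{equation}\label{eq:atom}
\sup_y\PP(\langle u,\bar Z_k\rangle=y)=O(k^{-1/2}).
\end{equation}
For the same reason, the laws of $\bar Z_k$ and $\bar Z_k+w$ are at total variation distance
$O(k^{-1/2})$ when $w=m-m'$, and hence for any fixed $w$ in the lattice spanned by such
differences. The quotient of $\ZZ^2$ by this lattice is cyclic, by Assumption \ref{Ass}(a). By the
Smith normal form, the lattice therefore contains a vector $w$ with $\gcd(w)=1$, which we fix.

Let $J_1,\dots,J_K$ be independent and uniform on $\{1,\dots,\lceil n^{1/8}\rceil\}$, and put
$z'_j:=z_j+J_jw$. Let $\mathcal G$ be generated by the marks and the steps $g_i$ with
$n_j<i\le n_j+\ell+1$, $j\le K$. Given $\mathcal G$, the vectors $z_1,z_2-z_1,\dots,z_K-z_{K-1}$ are
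independent, and each is a constant plus a sum of at least $n/(2K)$ steps. Hence
\begin{equation}\label{eq:jitter}
\|\PP(z\in\cdot\mid\mathcal G)-\PP(z'\in\cdot\mid\mathcal G)\|_{\TV}=O(n^{-3/8}).
\end{equation}
Finally, since $\gcd(w)=1$, for all $y\in\ZZ^2$ and $q\ge1$,
\begin{equation}\label{eq:residue}
\PP(y+J_1w\in q\ZZ^2)\le q^{-1}+n^{-1/8}.
\end{equation}

\begin{Lemma}\label{Lem:Generic}
For fixed $K$, with probability $1-o(1)$ the vector $z$ is generic and each cluster contains at
least $(\log n)^2$ switches $i$ of type $1$ with distinct $Z_i$.
\end{Lemma}

\begin{proof}
By \eqref{eq:Donsker}, the determinants in (G1) have order $\sqrt n\,\Diam\Delta$ in probability.

If $\langle u,\bar Z_1\rangle$ is constant, then this constant is a nonzero integer and (G2) holds for
$u$. Otherwise (G2) fails for $u$ with probability $O(n^{-1/4})$, by \eqref{eq:atom}. There are
$O(L^2)$ vectors $u$.

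For (G3), let $j$ be the last index with $q_j\ne0$, and condition on $z_1,\dots,z_{j-1}$. Applying
\eqref{eq:atom} to a non-constant coordinate of $z_j-z_{j-1}$, we see that the failure probability is
$O(n^{-1/4})$. There are $O(n^{1/10})$ vectors $q$.

Next fix $z$ satisfying (G2), and $|u|\le2L$. The number $\gcd(z_i'-z_j'+u)$ divides
$\det(w,z_i-z_j+u)$. This is a nonzero integer of size $O(n)$, so it has $n^{o(1)}$ divisors. By
\eqref{eq:residue}, $z'$ violates (G4) with probability at most $n^{o(1)}(n^{-\gamma}+n^{-1/8})$.
Then \eqref{eq:jitter} gives (G4) for $z$.

Lastly, take $\lceil\log n\rceil^3$ times in $[n_j,n_j+\ell)$, spaced $\lceil\log n\rceil^{14}$
apart. They are switches of type $1$ independently with probability $c_1$. By \eqref{eq:atom}, the
positions of the walk at these times are distinct with probability $1-O(1/\log n)$.
\end{proof}

\section{Irreducibility: from entropy to mixing}\label{Sec:Irr}

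In this section $d\ge2$, the integer $K$ is fixed, and $n,p\to\infty$ with $n\le(\log p)^3$.
Let $F^{\rm out}$ be the polynomial obtained from \eqref{eq:switch} by setting all cluster bits to
zero.

A random variable $\Xi$ is \emph{admissible} if it is a function of the skeleton and of the bits
outside the clusters, and it determines:
\begin{itemize}
\item $Z_n$ and $Z_{n_1},\dots,Z_{n_K}$, and hence the core;
\item the triples $(i,\tau(i),Z_i)$ for all switches $i$ in the clusters;
\item all terms of $F^{\rm out}$ whose $(t_1,t_2)$-exponent is outside the core.
\end{itemize}
None of the listed data depend on the cluster bits. We set
\[
I(\Xi):=-\log\PP(F^{\rm out}=f\mid\Xi)\big|_{f=F^{\rm out}} .
\]

\begin{Proposition}\label{Prop:Transfer}
For every $\epsilon>0$, every sufficiently large fixed $K$, and any admissible $\Xi$,
\[
\mathbf E\,D_\omega(n)\le\PP\big(I(\Xi)<\log(pn)\big)+\epsilon+o(1).
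\]
\end{Proposition}

The proof rests on a deterministic bound for the number of factors (Lemma \ref{Lem:Newton}), whose
mean is estimated in Lemma \ref{Lem:gcd}. Let
$\mathbb A:=\overline{\mathbb F}_p[t_3^{\pm1},\dots,t_d^{\pm1},s_1,\dots,s_e]$. We work in the unique
factorization domain $\mathbb A[t_1^{\pm1},t_2^{\pm1}]$. For a nonzero element $P$, let
$\Supp P\subset\ZZ^2$ be its set of exponents and $\Newt P$ the convex hull of $\Supp P$. Recall
Ostrowski's identity $\Newt(PP')=\Newt P+\Newt P'$ (see \cite{G01}). It implies that the oriented
edges of the Newton polygon of a factor of $P$ are integer vectors $\theta_EE$, where $E$ runs over
the oriented edges of $\Newt P$. Here $\theta_E\in[0,1]$ and $\sum_E\theta_EE=0$, and each $\theta_E$
is additive under products.

Let $z$ be generic, and let $U_1,\dots,U_K$ be nonzero with supports in the disc of radius $L$ about
the origin. List the vertices of $\Delta$ counterclockwise as $z_{j_1},\dots,z_{j_v}$, with indices
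modulo $v$. By (G2), the functional $\det(z_{j_{i+1}}-z_{j_i},\cdot)$ has a unique minimizer $u_i$ on
$\Supp U_{j_i}$ and a unique minimizer $u_i'$ on $\Supp U_{j_{i+1}}$. In both cases the next value is
larger by at least $n^{1/4}$. Define
\begin{equation}\label{eq:long}
E_i:=(z_{j_{i+1}}+u_i')-(z_{j_i}+u_i),\qquad
\mathsf g(z,U):=\gcd\big(\gcd(E_1),\dots,\gcd(E_v)\big).
\end{equation}

\begin{Lemma}\label{Lem:Newton}
Let $z$ and $U_j$ be as above, and let $P=\sum_jt^{z_j}U_j+P_0$, with $\Supp P_0$ in the core. For
large $n$, at most $\mathsf g(z,U)$ irreducible factors of $P$ divide none of $U_1,\dots,U_K$.
\end{Lemma}

\begin{proof}
{\sf Step 1.} We identify $\Newt P$. By (G1), any $z_j$ that is not a vertex of $\Delta$ is at
distance at least $n^{1/4}$ from $\partial\Delta$. Absorb the corresponding terms into $P_0$. Its
support then lies in $\Delta$, at distance at least $n^{1/4}/2$ from $\partial\Delta$.

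The sets $C_i:=z_{j_i}+\Supp U_{j_i}$ are disjoint from each other and from $\Supp P_0$, so they lie
in $\Supp P$. Their convex hull contains every point of $\Delta$ at distance at least $L$ from
$\partial\Delta$. Hence it equals $\Newt P$.

Call an edge of $\Newt P$ \emph{short} if both its ends are in the same $C_i$, and \emph{long}
otherwise. Moving the points $z_j$ by at most $L$ does not change the signs of the determinants in
(G1). So a counterclockwise long edge must lead from some $C_i$ to $C_{i+1}$. Such a move does not
change the minimizers $u_i,u_i'$ either, so this edge is $E_i$. Conversely, the same two facts show
that every $E_i$ is an edge. The short edges have length at most $2L$ each, and at most $7KL$ in
total.

\smallskip\noindent
{\sf Step 2.} Let $\Phi$ be an irreducible factor of $P$, and write $\theta_i:=\theta_{E_i}$ for its
coefficients on the long edges. By Step 1, $|\sum_i\theta_iE_i|\le7KL$. Therefore
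\[
\Big|\sum_i(\theta_{i-1}-\theta_i)z_{j_i}\Big|
=\Big|\sum_i\theta_i(z_{j_{i+1}}-z_{j_i})\Big|\le9KL .
\]
The denominator of $\theta_i$ divides $\gcd(E_i)$, which is at most $n^\gamma$ by (G4). So the
$\theta_i$ have a common denominator of size at most $n^{K\gamma}$. Since $9KLn^{K\gamma}<n^{1/4}$,
condition (G3) forces all $\theta_i$ to share one value $\theta(\Phi)$.

As $\theta(\Phi)E_i\in\ZZ^2$ for every $i$, this value is a multiple of $1/\mathsf g(z,U)$. The values
$\theta(\Phi)$, counted with multiplicity, add up to one. Hence at most $\mathsf g(z,U)$ factors have
$\theta(\Phi)>0$.

\smallskip\noindent
{\sf Step 3.} It remains to show that a factor with $\theta(\Phi)=0$ divides some $U_j$. If
$\Newt\Phi$ is a point, then $\Phi$ divides every coefficient of $P$, and so it divides $U_{j_1}$.

Otherwise $\Newt\Phi$ has perimeter at most $7KL$, and it has an edge whose primitive inner normal $u$
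satisfies $|u|\le2L$. By (G2), $\langle u,z_j\rangle$ is minimized at a single vertex $z_j$, by a
margin of $n^{1/4}$. Make a unimodular change of variables from $(t_1,t_2)$ to $(x,y)$, with entries
$O(L)$, such that the degree in $y$ is $\langle u,\cdot\rangle$. Multiply $\Phi$ and $U_j$ by monomials
so that they lie in $\mathbb A[x,y]$ and are divisible by neither $x$ nor $y$. Their degrees are then
$O(L^2)$, and $\Phi(x,0)$ has at least two terms. Up to a monomial,
\[
P=U_j+y^MP_1,\qquad P_1\in\mathbb A[x^{\pm1},y],\qquad M\ge n^{1/5}.
\]

Suppose that $\Phi\nmid U_j$. Taking the resultant in $x$, we find in the ideal $(\Phi,U_j)$ an element
$y^k\rho(y)$ with $\rho\in\mathbb A[y]$, $\rho(0)\ne0$ and $k=O(L^4)<M$. Since $\Phi\mid P$ and
$y\nmid\Phi$, it follows that $\Phi$ divides $\rho(y)+y^{M-k}P_2$ in $\mathbb A[x^{\pm1},y]$, for some
$P_2$ in this ring. Setting $y=0$ shows that $\Phi(x,0)$ divides $\rho(0)\in\mathbb A\setminus\{0\}$.
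This is impossible, because $\Phi(x,0)$ has two terms.
\end{proof}

Now let $\varepsilon_i'$ be further independent fair bits, and from here on put
\begin{equation}\label{eq:U}
U_j:=\sum_{i\text{ in cluster }j}(\varepsilon_i-\varepsilon_i')\,t^{Z_i-Z_{n_j}}Q_{\tau(i)} .
\end{equation}
For large $n$, its support lies in the disc of radius $L$. All integer polynomials below have
coefficients $O(n)$, so reduction modulo $p$ does not remove any of their terms. Let $\mathcal H$ be
the event that the conclusions of Lemma \ref{Lem:Generic} hold and $\Delta$ has at least $v_0$
vertices.

\begin{Lemma}\label{Lem:gcd}
For $v_0\ge4$ and fixed $K$,
\[
\limsup_{n\to\infty}\EE\big[\mathsf g(z,U)-1;\ \mathcal H,\ U_1\cdots U_K\ne0\big]
\le\delta(v_0):=\sum_{q\ge2}q\Big(\frac3{2q}\Big)^{v_0-1},
\]
and $\delta(v_0)\to0$ as $v_0\to\infty$.
\end{Lemma}

\begin{proof}
Condition on $\mathcal G$ and the $\varepsilon'_i$. This fixes $U$, which we may assume has no zero
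entry. Let $\Psi(z):=\mathsf g(z,U)-1$ if $z$ is generic and its hull has at least $v_0$ vertices,
and $\Psi(z):=0$ otherwise. By (G4), $0\le\Psi\le n^\gamma$. So by \eqref{eq:jitter} it suffices to
bound $\EE[\Psi(z')\mid z]$.

Given $z$, any two generic values of $z'$ differ by $O(n^{1/8})$. By the margins in (G1) and (G2),
they have the same indices $j_i$ and the same minimizers $u_i,u_i'$. Thus, whenever $z'$ is generic,
the vectors in \eqref{eq:long} are $E_i=y_i+(J_{j_{i+1}}-J_{j_i})w$, with $y_i$ not depending on $J$.
Reveal $J_{j_1},J_{j_2},\dots$ in turn and use \eqref{eq:residue}. For $2\le q\le n^\gamma$, this gives
$\PP(\Psi(z')=q-1\mid z)\le(3/(2q))^{v_0-1}$. Summing over $q$ proves the bound, and
$\delta(v_0)\to0$ by dominated convergence.
\end{proof}

We use two bounds on numbers of zeros. First, a nonzero Laurent polynomial over $\Fp$, with all
exponents at most $N\ge1$ in absolute value, vanishes on a fraction
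\begin{equation}\label{eq:SZ}
O(N/p)
\end{equation}
of $\Omega_p$. This is the Schwartz--Zippel lemma, and it holds for $d=1$ too.

Second, an absolutely irreducible polynomial of degree $N$ in $m\ge2$ variables over $\Fp$ has at most
$p^{m-1}+N^2p^{m-3/2}+5N^{13/3}p^{m-2}$ zeros in $\Fp^m$ \cite{CM06}. If an irreducible polynomial over
$\overline{\mathbb F}_p$ is not proportional to one over $\Fp$, its zeros in $\Fp^m$ are also zeros of
its Frobenius conjugate. By B\'ezout's inequality there are then at most $N^2p^{m-2}$ of them. Since
$n\le(\log p)^3$, every irreducible $\Phi\in\mathbb A[t_1^{\pm1},t_2^{\pm1}]$ with exponents $O(n)$
satisfies, uniformly,
\begin{equation}\label{eq:LW}
\mathbf E\,\mathbf 1\{\Phi(\omega)=0\}\le(1+o(1))/p .
\end{equation}

\begin{proof}[Proof of Proposition \ref{Prop:Transfer}]
Choose $v_0$ with $\delta(v_0)\le\epsilon^2/4$. By Lemmas \ref{Lem:Hull}(iii) and \ref{Lem:Generic},
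$\PP(\mathcal H^c)\le\epsilon/2+o(1)$ for all large $K$. Note that $\Xi$ determines whether
$\mathcal H$ occurs.

Call $\omega$ \emph{good} if no nonzero polynomial that can arise in \eqref{eq:U} vanishes at $\omega$.
There are $e^{O(\ell)}=p^{o(1)}$ such polynomials. By \eqref{eq:SZ}, a fraction $1-o(1)$ of $\Omega_p$
is good.

Let $\alpha:=\PP(I(\Xi)\ge\log(pn)\mid\Xi)$. When $\alpha>0$, let $\nu$ be the law of $F_n$ conditioned
on $\Xi$ and on $I(\Xi)\ge\log(pn)$, and let $\nu_\omega$ be its image under evaluation at $\omega$.
Since $\Xi$ determines $Z_n$ and $\pi$ is translation invariant, \eqref{eq:law} gives
\begin{equation}\label{eq:split}
D_\omega(n)\le\EE[1-\alpha]+\PP(\mathcal H^c)+\EE\big[\alpha\|\nu_\omega-\pi\|_{\TV};\,\mathcal H\big].
\end{equation}

Fix a value of $\Xi$ for which $\mathcal H$ occurs. Let $P$ be the difference of two independent samples
from $\nu$, and write $\PP_\nu$ for their joint law. By Cauchy--Schwarz,
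\[
4\|\nu_\omega-\pi\|_{\TV}^2\le p\,\PP_\nu(P(\omega)=0)-1 .
\]
Under the conditioning, the cluster bits are still fair and independent of $F^{\rm out}$. By
admissibility, $P=\sum_jt^{Z_{n_j}}U_j+P_0$, with $U_j$ as in \eqref{eq:U} and $\Supp P_0$ in the core.
Monomials in $t_3,\dots,t_d$ are units of $\mathbb A$, so this is the form required in Lemma
\ref{Lem:Newton}. We distinguish three cases.
\begin{itemize}
\item $P=0$. This has probability at most $1/(\alpha pn)$, which bounds every atom of $F^{\rm out}$
under the conditioning.
\item $P\ne0$ and some $U_j=0$. On $\mathcal H$ this has probability at most $K2^{-(\log n)^2}$. By
\eqref{eq:SZ}, $P$ then vanishes on a fraction $O(n/p)$ of $\Omega_p$.
\item No $U_j$ is zero. A factor of some $U_j$ does not vanish at any good $\omega$. By Lemma
\ref{Lem:Newton} and \eqref{eq:LW}, the good zeros of $P$ form a fraction at most
$(1+o(1))\,\mathsf g(z,U)/p$ of $\Omega_p$.
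\end{itemize}
Put $\beta:=\EE[\mathsf g(z,U)-1;\,U_1\cdots U_K\neq0\mid\Xi]$. Adding the three contributions, we get,
uniformly on $\mathcal H$,
\[
4\,\mathbf E\big[\alpha^2\|\nu_\omega-\pi\|_{\TV}^2;\ \omega\text{ good}\big]\le2\beta+o(1).
\]
By Lemma \ref{Lem:gcd} and Cauchy--Schwarz, the $\omega$-average of the last term in \eqref{eq:split} is
at most $\epsilon/2+o(1)$. This completes the proof.
\end{proof}

\section{Mixing: Proof of Theorem \ref{Thm:Main}}\label{Sec:Mix}

All three lower bounds come from the following consequence of \eqref{eq:law}. For every $\omega$ and
every finite $\Gamma'\subset\Gamma$,
\begin{equation}\label{eq:lower}
D_\omega(n)\ge\PP(W_n\in\Gamma')-\sharp\Gamma'/p .
\end{equation}

\subsection{The centered case with $d=1$}
Newton polygons are of no use in one variable. Instead we use the fact that reducing the number of
switches at each site by a small power of $n$ loses only a small part of the entropy.

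\begin{proof}[Proof of Theorem \ref{Thm:Main}(a)]
Let $n=\lfloor u(\log p/\log\log p)^2\rfloor$ and $y_0:=2/(r\sigma\sqrt u)$, so that
\begin{equation}\label{eq:scale}
\tfrac r4\,\sigma y_0\sqrt n\,\log n\sim\log p .
\end{equation}
The law of $\mathcal W$ is continuous and has full support in $(0,\infty)$ \cite{F51}. Apply
Proposition \ref{Prop:Count} with $\rho_n=\sigma y\sqrt n$ for $y<y_0$. Together with \eqref{eq:range1}
and \eqref{eq:lower}, it gives $\min_\omega D_\omega(n)\ge\PP(\mathcal W<y_0)-o(1)$. It thus suffices to
show that $\mathbf ED_\omega(n)\le\PP(\mathcal W<y_0)+o(1)$.

Fix $\epsilon\in(0,\frac13)$, and set $m:=\lceil15/\epsilon\rceil$,
$M:=\lceil n^{(1-\epsilon)/2}\rceil$ and $M':=\lceil n^{(1-3\epsilon)/2}\rceil$. Let $V$ be the set of
sites $z$ such that $z,z+1,\dots,z+m$ are all rich. This set is determined by the skeleton. By Lemma
\ref{Lem:Rich} and \eqref{eq:range1}, $\sharp V/\sqrt n\Rightarrow\sigma\mathcal W$. In view of
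\eqref{eq:scale}, the inequality
\begin{equation}\label{eq:enough}
(M')^{r\sharp V/2}\ge p
\end{equation}
fails with probability tending to $\PP((1-3\epsilon)\mathcal W<y_0)$. Fix a skeleton satisfying
\eqref{eq:enough}, and let $\nu_\omega$ be the conditional law of $F_n(\omega)$. Since $\epsilon$ is
arbitrary, it remains to show that $\mathbf E\|\nu_\omega-\pi\|_{\TV}\to0$, uniformly over such skeletons.

Write $\|\cdot\|$ for the distance to the nearest integer. For $\xi\in\Fp$, let
\[
\psi(\xi):=\sum_{k\le r}\sum_{z\in V}\Big\|\frac{\xi a^zQ_k(\omega)}p\Big\|^2,\qquad
\lambda(\xi):=\prod_{k\le r}\prod_{z\in V}\cos^{2M'}\Big(\frac{\pi\xi a^zQ_k(\omega)}p\Big).
\]
Consider the polynomial $\sum_{k\le r,z\in V}N_{k,z}t^zQ_k$, where the $N_{k,z}$ are i.i.d.\
Binomial$(M',\frac12)$. By Parseval's identity, $p^{-1}\sum_\xi\lambda(\xi)$ is the probability that two
independent copies of it agree at $\omega$. The $Q_k$ are linearly independent, and each $N_{k,z}$ has
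atoms at most $(M')^{-1/2}$. So by \eqref{eq:enough}, the two copies are the same polynomial with
probability at most $1/p$. Now \eqref{eq:SZ} gives $\mathbf E\sum_\xi\lambda(\xi)=O(n)$. Therefore a
fraction $1-o(1)$ of all $\omega$ have the following two properties:
\begin{enumerate}
\item[(i)] $\sum_\xi\lambda(\xi)\le n^2$;
\item[(ii)] $a$ is not a root of any nonzero integer polynomial of degree at most $m$ with coefficients
in $[-n,n]$.
\end{enumerate}

For such $\omega$ we claim that
\begin{equation}\label{eq:gap}
\max_{0\le i\le m}\psi(a^i\xi)\ge n^{-\epsilon/2}/M'\qquad\text{for all }\xi\ne0 .
\end{equation}
Suppose this fails for some $\xi\neq0$. Consider the elements $\zeta=\sum_{i\le m}k_ia^i\xi$, with integers
$0\le k_i\le n^{\epsilon/5}$. By (ii) they are distinct, so there are at least $n^3$ of them. Since
$\sqrt\psi$ is subadditive, each satisfies $M'\psi(\zeta)=O(n^{-\epsilon/10})$. Hence
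$\lambda(\zeta)\ge1-\pi^2M'\psi(\zeta)\ge\frac12$, contradicting (i).

Every site of $V$ and of $V+i$, $i\le m$, carries at least $M$ switches of each type. Using
\eqref{eq:switch}, the bound $\cos^2(\pi x)\le e^{-4\|x\|^2}$ and \eqref{eq:gap}, we obtain for $\xi\ne0$
\[
|\widehat{\nu_\omega}(\xi)|^2\le\lambda(\xi)\exp\Big(-4(M-M')\max_{i\le m}\psi(a^i\xi)\Big)
\le\lambda(\xi)\,e^{-n^{\epsilon/2}} .
\]
By (i), $4\|\nu_\omega-\pi\|^2_{\TV}\le\sum_{\xi\ne0}|\widehat{\nu_\omega}(\xi)|^2\le n^2e^{-n^{\epsilon/2}}\to0$.
\end{proof}

\subsection{The centered case with $d=2$}

\begin{proof}[Proof of Theorem \ref{Thm:Main}(b)]
Put $\bar\rho_n:=2\pi\sqrt{\det\Sigma}\,n/\log n$. If $n\sim uT_p$ for a fixed $u>0$, then
\begin{equation}\label{eq:scale2}
\tfrac r2\,\bar\rho_n\log\log n\sim u\log p .
\end{equation}
For $u<1$, apply Proposition \ref{Prop:Count} with $\rho_n=u^{-1/2}\bar\rho_n$. By \eqref{eq:range} and
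\eqref{eq:lower}, $\min_\omega D_\omega(n)\to1$.

Now let $u>1$, and take any $\epsilon>0$ with $(1-4\epsilon)u>1$. Planar Brownian motion visits all four
quadrants immediately. So by \eqref{eq:Donsker} we can choose $\eta>0$ such that, for large $n$, the hull
of $\{S_nZ_j\}_{j\le\epsilon n}$ contains the disc of radius $\eta$ about $0$ with probability at least
$1-\epsilon^2$. By the Markov property, the expected number of sites first visited at a time
$i\le(1-\epsilon)n$ that is not $\eta$-deep is then at most $\epsilon^2\EE R_n$.

Choose $K$ large enough for Lemma \ref{Lem:Hull}(ii) and Proposition \ref{Prop:Transfer}. Call a site $z$
\emph{free} if it is rich, it is not visited during any of the intervals $[n_j-1,n_j+\ell]$, and every
$t^zQ_k$ is supported in the core. Combine the preceding bound with Markov's inequality, \eqref{eq:range},
Lemma \ref{Lem:Rich} and Lemma \ref{Lem:Hull}(ii). With probability at least $1-2\epsilon-o(1)$, there are
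at least $(1-3\epsilon)\bar\rho_n$ free sites.

The skeleton and the bits at the times $n_j-1$ (when these are switches) determine the core. Let $\Xi$
consist of these data, together with every bit $\varepsilon_i$ outside the clusters whose term
$t^{Z_i}Q_{\tau(i)}$ is not supported in the core. Then $\Xi$ is admissible, and given $\Xi$ the bits at
free sites are independent and fair. The $Q_k$ are linearly independent, so $\Xi$ and $F^{\rm out}$
determine the sum of the bits of each type at each free site. These sums are independent binomials with at
least $(\log n)^{1-\epsilon}$ trials. Hence, with probability at least $1-2\epsilon-o(1)$,
\[
I(\Xi)\ge\tfrac r2(1-3\epsilon)(1-\epsilon)\,\bar\rho_n\log\log n\ge\log(pn),
\]
where the last step uses \eqref{eq:scale2}. Proposition \ref{Prop:Transfer} gives
$\mathbf ED_\omega(n)\le3\epsilon+o(1)$. As $\epsilon$ can be arbitrarily small, $\mathbf ED_\omega(n)\to0$.
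\end{proof}

\subsection{The transient case}

\begin{proof}[Proof of Theorem \ref{Thm:Main}(c)]
By Lemma \ref{Lem:h}, $h>0$. Let $n\sim uh^{-1}\log p$. By \eqref{eq:SMB}, $W_n$ lies with probability
$1-o(1)$ in a set of size $p^{u+o(1)}$. So for $u<1$, \eqref{eq:lower} gives $\min_\omega D_\omega(n)\to1$.

Let $u>1$ and $\epsilon>0$. By Lemma \ref{Lem:Hull}(i), we can choose $\eta$ such that, with probability at
least $1-\epsilon$, at most $\epsilon n$ times fail to be $\eta$-deep. Choose $K$ large enough for Lemma
\ref{Lem:Hull}(ii) and Proposition \ref{Prop:Transfer}. Let $\Xi$ consist of exactly the data listed in the
definition of admissibility. We show that $\Xi$ carries little information.

Cut the walk into blocks of $N$ steps, with $N\ge2$ fixed. Call a block \emph{shallow} if it contains no
$\eta$-deep time, or if it is the last block. With probability at least $1-2\epsilon$, the shallow blocks
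have at most $\epsilon n+N$ steps in total, and the other blocks contribute to $F_n$ only terms in the core.
On this event $\Xi$ is determined by:
\begin{itemize}
\item the positions of $Z$ at the ends of the blocks and at the times $n_j$;
\item the set of shallow blocks and the steps in them;
\item the marks and steps in the intervals $[n_j,n_j+\ell+1]$.
\end{itemize}
So $\Xi$ then belongs to a deterministic set of size at most $\exp(C_0(\epsilon+N^{-1}\log N)n+o(n))$, where
$C_0$ depends only on $\mu$. Take $N$ with $N^{-1}\log N\le\epsilon$, and let $\mathsf p(\Xi)$ be the
probability of the observed value of $\Xi$. With probability at least $1-2\epsilon-o(1)$, we have
$\mathsf p(\Xi)\ge e^{-3C_0\epsilon n}$.

The element $W_n$ is a function of $\Xi$, of $F^{\rm out}$, and of at most $K\ell$ fair bits that are
conditionally independent of $F^{\rm out}$. Hence
\[
\mu^{*n}(W_n)\ge\mathsf p(\Xi)\,e^{-I(\Xi)}\,2^{-K\ell}.
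\]
By \eqref{eq:SMB}, it follows that $I(\Xi)\ge(h-4C_0\epsilon)n$ with probability at least
$1-2\epsilon-o(1)$. For small $\epsilon$ this exceeds $\log(pn)$, because $u>1$. Proposition
\ref{Prop:Transfer} now gives $\mathbf ED_\omega(n)\le3\epsilon+o(1)$. Letting $\epsilon\to0$ completes the
proof.
\end{proof}

\end{document}
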